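\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\FF}{\mathbb{F}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vect}{Vec}

\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{quest}{Question}
\newtheorem{rmk}{Remark}
\newtheorem{thm}{Theorem}

\title{Logarithmic genus determines unitary modular categories and separates their isotopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
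\begin{abstract}
We show that a unitary modular category of dimension at most $\Delta$ is determined by the projective representation of the mapping class group of one closed surface of genus $O(\log\Delta)$, and that no smaller order of growth suffices. The proof rests on the fact that a strand passing at random over and under $n$ handles is traced out up to an error exponentially small in $n$. This determines, up to a constant factor, how far beyond the torus one has to go to classify topological order.
\end{abstract}
\maketitle

\section{Introduction}

A modular category assigns to each closed surface $\Sigma_g$ a projective representation $V_g$ of its mapping class group. On the torus this representation is generated by the modular data $S$ and $T$, on which most classification results are built. Mignard and Schauenburg found that inequivalent categories can share their modular data \cite{MS}. Delaney, Kim and Plavnik named such categories {\it modular isotopes} and showed that the Mignard-Schauenburg examples are zestings of one another \cite{DKP}.

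These examples started a search for an invariant to replace the modular data. The Whitehead link \cite{BDGRTW}, the Borromean rings \cite{KMS} and many other small links \cite{DT} tell the smallest examples apart. So does $V_2$, as was shown by Wen and Wen, who proposed higher genus representations as a way to characterize topological order \cite{WW}. Each of these results concerns one family of categories, and Luo and Tian have since found isotopes that the Whitehead link does not separate \cite{LT}. In the other direction, McNamara and Wang proved that a unitary field theory is determined by its partition functions on all closed manifolds \cite{MW}. None of these works says how much topology is needed to identify a given category.

Our main result answers this question for the unitary modular categories, which are the ones that describe anyons. We write $\dim(\CC)=\sum_a d_a^2$.

\medskip
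\noindent\textbf{Theorem \ref{thm:main}.}
Let $\CC$ and $\DD$ be unitary modular categories of dimension at most $\Delta$, and let $g\ge 84\log_2\Delta+500$. The following are equivalent.
\begin{enumerate}
\item $\CC$ and $\DD$ are ribbon equivalent.
\item The projective representations $V_g(\CC)$ and $V_g(\DD)$ of $\Mod(\Sigma_g)$ are isomorphic.
\item $\CC$ and $\DD$ have the same Reshetikhin-Turaev invariant on every closed oriented 3-manifold of Heegaard genus at most $2g+1$.
\end{enumerate}
\medskip

Condition (2) involves no matching of simple objects, no basis and no vacuum vector. Thus the Dehn twist matrices in a single genus, taken up to simultaneous conjugation, are a complete invariant of size $\Delta^{O(\log\Delta)}$. We have not tried to improve the constants, but the logarithm is optimal.

\medskip
\noindent\textbf{Theorem \ref{thm:sharp}.}
For every $g\ge1$ there are inequivalent unitary modular categories of dimension $2^{16g+20}$ with isomorphic mapping class group representations in every genus at most $g$ and equal invariants on all closed oriented 3-manifolds of Heegaard genus at most $2g+1$.
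\medskip

The proof of Theorem \ref{thm:main} begins with an observation about braids. There are $2^n$ ways to carry a strand across $n$ handles, passing over or under one foot of each, and modularity makes the resulting operators exactly orthogonal. We use this twice. It shows that $4n+1$ handles can be expressed, with no error, through $2n$ handles once $n$ is a large enough multiple of $\log\Delta$, and this reduces all invariants to logarithmic genus. It also shows that the vacuum projection of a handle agrees on most of $V_g$ with an operator defined by the representation alone.

The paper is organized as follows. Section \ref{sec:prelim} recalls the representations and sets up the bookkeeping for cobordisms of small width. Section \ref{sec:erase} contains the estimates. Section \ref{sec:width} shows that cobordisms of logarithmic width determine the category. Section \ref{sec:main} proves Theorems \ref{thm:main} and \ref{thm:sharp} and closes with some open questions.

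\section{Preliminaries}
\label{sec:prelim}

Sections \ref{sec:cats} and \ref{sec:reps} collect standard material, for which we refer to \cite{BK,Tur}. Section \ref{sec:words} introduces the notion of agreement between two categories that is used in the rest of the paper.

\subsection{Unitary modular categories}
\label{sec:cats}

Let $\CC$ be a strict unitary modular category with its positive spherical structure. Simple objects $a\in\Irr(\CC)$ have dimensions $d_a\ge1$ and twists $\theta_a$. Put $D=\sqrt{\dim(\CC)}$ and $\xi=D^{-1}\sum_a d_a^2\theta_a$. We write $1$ for identity morphisms and omit them from tensor products when no confusion can arise.

The $C^*$-algebra $\End(Y)$ has the normalized trace $\tau=\Tr/d_Y$ and the norms $\|y\|_1=\tau(|y|)$ and $\|y\|_2=\tau(y^*y)^{1/2}$. The normalized right partial trace $E:\End(Y\otimes U)\to\End(Y)$ preserves $\tau$ and satisfies the Pimsner-Popa inequality \cite{LR}
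\begin{align}
\label{eq:PP}
y\le d_U^2\,E(y)\otimes 1_U\qquad\text{for }y\ge0.
\end{align}
Modularity enters through the {\it killing property}: a loop colored by $D^{-2}\sum_b d_b\,b$ around a strand $U$ is the orthogonal projection onto the $\one$-isotypic part of $U$.

\subsection{Mapping class group representations}
\label{sec:reps}

Put
\[X=\bigoplus_{a\in\Irr(\CC)}a\otimes a^*,\qquad d_X=D^2,\qquad X^k=X^{\otimes k}.\]
We call each factor $X$ a {\it handle} and the strands $a$ and $a^*$ its {\it feet}. Let $p_a\in\End(X)$ be the projection onto $a\otimes a^*$, let $\iota:\one\to X$ be the inclusion of the summand $a=\one$, and let $p=\iota\iota^*$ be the {\it vacuum projection}. We write $p^{(i)}$ for $p$ acting on the $i$th handle.

View $\Sigma_k$ as the boundary of a thickened disk with $k$ holes in a row, and let $\Sigma_{k,1}$ be the complement of a small disk on the bottom edge. Cut the handlebody along $k$ disks joining the holes to the top edge. This identifies the space of skeins having one $Y$-colored end in the small disk with $\Hom(Y,X^k)$. We multiply the summand with labels $a_1,\dots,a_k$ by $(d_{a_1}\cdots d_{a_k})^{-1/2}$, which makes the identification unitary. Let $\alpha_i$ bound the $i$th cutting disk, let $\beta_i$ go around the $i$th hole, and let $\gamma_i$ bound the disk between holes $i$ and $i+1$. The Dehn twists along these curves are the Lickorish generators of $\Mod(\Sigma_{k,1})$ \cite{FM}. We use the following properties of the Reshetikhin-Turaev theory, see \cite{Tur,BK} and, for this model, \cite{Lyu,Rob}.

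\begin{enumerate}[label=(R\arabic*)]
\item Pushing an oriented simple closed curve $\delta$ colored by $c$ into the handlebody gives an operator $W_c(\delta)\in\End(X^k)$. The Dehn twist along $\delta$ acts by a unitary linear combination $t_\delta$ of the $W_c(\delta)$. The $t_\delta$ define a projective representation $\rho$ of $\Mod(\Sigma_{k,1})$, and conjugation by $\rho(\varphi)$ takes $W_c(\delta)$ to $W_c(\varphi\delta)$ and $t_\delta$ to $t_{\varphi\delta}$. A curve lying in some consecutive handles acts only on those factors. The action on $V_k=\Hom(\one,X^k)$ is the representation of $\Mod(\Sigma_k)$, and $\dim V_k=\sum_a(D/d_a)^{2k-2}$.

\item If $\delta$ misses all the $\alpha_i$, then $t_\delta$ is the framed braid giving a full twist to the feet that $\delta$ encloses. Hence every pure braid on the $2k$ feet is a product of twists. The braiding of two handles also represents a mapping class: $c_{X,X}=\kappa\varsigma$, where $\varsigma$ is a product of Lickorish generators and their inverses that does not depend on $\CC$, and $\kappa$ is a scalar.

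\item On one handle, $W_c(\alpha)=\sum_a(S_{c,a}/S_{\one,a})p_a$. These operators have the same span as the $p_a$, with $\tau(W_c(\alpha))=\delta_{c,\one}$ and $p=D^{-2}\sum_c d_cW_c(\alpha)$. Each block $p_aW_c(\beta)p_a$ is a sum of diagrams in which a $c$-colored rung joins the two feet.

\item Let $Z_\CC$ be the invariant of closed 3-manifolds, normalized by $Z_\CC(S^3)=1/D$. If $x$ is a product of twists representing $\varphi$, then $(\iota^*)^{\otimes k}x\,\iota^{\otimes k}$ is $D^{1-k}\xi^e$ times the invariant of the Heegaard splitting defined by $\varphi$, and the trace of $x$ on $V_k$ is $\xi^{e'}$ times the invariant of the mapping torus of $\varphi$. The integers $e$ and $e'$ do not depend on $\CC$.
\end{enumerate}

The multiplicity of $\one$ in an object is at most the dimension of the object, and $\dim V_k\ge D^{2k-2}$. Therefore every projection $z\in\End(X^k)$ satisfies
\begin{align}
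\label{eq:rank}
\rank(z|_{V_k})\le\tau(z)D^{2k}\le D^2\tau(z)\dim V_k.
\end{align}

\subsection{Words and their width}
\label{sec:words}

A {\it word} is a composable string of the symbols
\[\iota:X^0\to X,\qquad \iota^*:X\to X^0,\qquad t_\alpha^{\pm1},t_\beta^{\pm1}:X\to X,\qquad t_\gamma^{\pm1}:X^2\to X^2,\]
each tensored on both sides with identities of powers of $X$. Its {\it width} is the largest $k$ for which $X^k$ occurs as a source or target in the string. It is {\it closed} if it goes from $X^0$ to $X^0$. Words are formal expressions and can be evaluated in any unitary modular category. The adjoint of a word is a word of the same width.

A {\it monomial of genus $k$} is a product of the operators $t_{\alpha_i}^{\pm1}$, $t_{\beta_i}^{\pm1}$, $t_{\gamma_i}^{\pm1}$ and $p^{(i)}$ on $X^k$. The monomials span a $*$-algebra $\QQ_k\subset\End(X^k)$. We put $\langle x\rangle=(\iota^*)^{\otimes k}x\,\iota^{\otimes k}$.

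\begin{defn}
We write $\CC\sim_k\DD$ if $\langle x\rangle_\CC=\langle x\rangle_\DD$ for every monomial $x$ of genus $k$.
\end{defn}

This relation implies $\CC\sim_j\DD$ for $j\le k$. For a nonseparating curve $\delta$, the projection $P_\delta=D^{-2}\sum_c d_cW_c(\delta)$ is conjugate to $p^{(1)}$ by a mapping class, so it is a monomial that does not depend on $\CC$. We have $\langle P_\beta\rangle=D^{-2}$, $\langle t_\beta\rangle=\xi/D$ and $\langle\varsigma\rangle=\kappa^{-1}$. Hence two categories with $\CC\sim_2\DD$ have the same $D$, $\xi$ and $\kappa$.

\begin{lem}
\label{lem:pad}
Let $w:X^i\to X^j$ be a word of width at most $k$. There are a monomial $x$ of genus $k$ and an integer $e$, not depending on $\CC$, such that
\[w=\kappa^e\,\big((\iota^*)^{\otimes(k-j)}\otimes1\big)\,x\,\big(\iota^{\otimes(k-i)}\otimes1\big).\]
In particular, if $\CC\sim_k\DD$ with $k\ge2$, then closed words of width at most $k$ have the same values in $\CC$ and $\DD$.
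\end{lem}
\begin{proof}
Keep the unused handles on the left in the state $\iota$. By naturality of the braiding, a symbol $\iota$ amounts to braiding an unused handle into place. A symbol $\iota^*$ amounts to applying $p$ and braiding that handle back to the left. Now apply (R2).
\end{proof}

Let $\delta$ be the curve around both holes in genus two. The skein $W_a(\delta)(\iota\otimes\iota)$ is one $a$-colored loop, which corresponds to $d_a^{-1}$ times a pair of nested cups in $\Hom(\one,a\otimes a^*\otimes a\otimes a^*)$. Thus $D^2P_\delta(\iota\otimes\iota)$ is the sum of these nested cups over $a$, which is the standard coevaluation of $X$. Nesting $k$ copies, we find that the coevaluation $\cup_k:\one\to X^k\otimes X^k$ is $D^{2k}$ times a word of width $2k$.

\begin{lem}
\label{lem:transfer}
Suppose that $\CC\sim_k\DD$ with $k\ge2$, and let $r$ be a formal linear combination of words $X^j\to X^j$ of width at most $k-j$. If $r$ vanishes in $\CC$, then it vanishes in $\DD$.
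\end{lem}
\begin{proof}
The number $\Tr(r^*r)=\cup_j^*(r^*r\otimes1)\cup_j$ is a combination of closed words of width at most $k$. It is the same in both categories by Lemma \ref{lem:pad}, and the trace is positive definite.
\end{proof}

\section{Mapping classes erase handles}
\label{sec:erase}

From now until the end of Section \ref{sec:vacuum} we fix $\Delta\ge1$, consider only categories with $D^2\le\Delta$, and put
\[n=\lceil7\log_2\Delta\rceil+40,\qquad \ell=4n+1,\qquad m=10n+2.\]
These numbers satisfy
\begin{align}
\label{eq:n}
2^n\ge2^{11}m^3\Delta^6.
\end{align}
Indeed, $6\log_2\Delta\le\frac67(n-40)$, so it suffices that $n/7+23\ge3\log_2(10n+2)$. This holds at $n=40$, and from there on the left side has the larger derivative.

In this section we show that $n$ handles in the tracial state can absorb other handles without being noticeably disturbed. The argument is modeled on the random subproducts of Erd\H{o}s and R\'enyi \cite{ER} and on decoupling in quantum information theory \cite{HHWY}.

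\subsection{Passing a strand over and under}

For a simple object $a$, let $\sigma_\pm:a\otimes X\to X\otimes a$ be the following braids. On the summand $b\otimes b^*$ the strand $a$ passes over $b$ in $\sigma_+$ and under $b$ in $\sigma_-$, and it passes over $b^*$ in both. Then $\mu=\sigma_+^{-1}\sigma_-$ is the inverse double braiding of $a$ with the left foot of the handle. For $s\in\{\pm\}^n$ let $\sigma_s:a\otimes X^n\to X^n\otimes a$ cross the $i$th handle by $\sigma_{s_i}$, and define the pure braid
\[u_s=\sigma_{+\cdots+}^{-1}\,\sigma_s\in\End(a\otimes X^n).\]
For $y\in\Hom(Y\otimes a,Y'\otimes a')$ with $a,a'\in\Irr(\CC)$, let $e(y)\in\Hom(Y,Y')$ be the normalized right partial trace of $y$ if $a=a'$, and zero otherwise. Write $[y]=\Tr(y^*y)$.

\begin{lem}
\label{lem:overunder}
\begin{enumerate}
\item If $a\ne\one$ and $s\ne s'$, then $\Tr(u_s^*u_{s'})=0$.
\item For every $y\in\Hom(Y\otimes a,Y'\otimes a')$,
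\[\Big[\,2^{-n}\sum_s u_s(y\otimes1_{X^n})u_s^*-e(y)\otimes1\,\Big]\le2^{-n}\,[y\otimes1_{X^n}].\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $i$ be the last index with $s_i\ne s_i'$. Then $u_s^*u_{s'}=\sigma_s^{-1}\sigma_{s'}=A\mu^{\pm1}B$, where $\mu$ involves the $i$th handle and $A$ and $B$ involve only earlier handles. In the partial trace over the $i$th handle, the right foot contributes $d_b$ and the left foot becomes a $b$-colored loop around $a$. The sum over $b$ vanishes by the killing property.

(2) The map $y\mapsto e(y)\otimes1_a$ is an orthogonal projection whose image commutes with the $u_s$. So we may assume $e(y)=0$. Consider a single handle and put
\[y_\pm=\sigma_\pm(y\otimes1_X)\sigma_\pm^{-1}\in\Hom(Y\otimes X\otimes a,\,Y'\otimes X\otimes a').\]
When the last strand is closed, Reidemeister II moves pull it back across both feet. Thus $e(y_\pm)=e(y)\otimes1_X=0$.

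Next we claim that $\Tr(y_+^*y_-)=\Tr\big((y^*\otimes1)\,\mu(y\otimes1)\mu^{-1}\big)$ is zero. By semisimplicity, $y$ is a sum of terms $(y'\otimes1_{a'})(1_Y\otimes v)$ with $v:a\to c\otimes a'$, $y':Y\otimes c\to Y'$ and $c$ simple. The terms with $c=\one$ add up to $e(y)\otimes1=0$. In any other term, slide $\mu^{-1}$ past $v$. The left foot of the handle now circles $c\otimes a'$ in one direction and $a'$ in the other, so it circles only $c$. The partial trace over the handle vanishes by the killing property, and the claim follows.

Therefore $\bar y=\frac12(y_++y_-)$ satisfies $e(\bar y)=0$ and $[\bar y]=\frac12[y\otimes1_X]$. Repeat the step $n$ times and conjugate by the unitary $\sigma_{+\cdots+}^{-1}$.
\end{proof}

Let $K\subset\QQ_{1+n}$ be the closure of the group generated by the twists on $X\otimes X^n$. For any object $Y$, define
\[\mathsf T(y)=\int_K u\,y\,u^*\,du,\qquad y\in\End(Y\otimes X\otimes X^n),\]
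using the Haar probability measure. This is the orthogonal projection onto the commutant of $K$.

\begin{prop}
\label{prop:twirl}
Put $\varepsilon=3\cdot2^{-n/2}$. For every $Y$ and every $y\in\End(Y\otimes X)$,
\[\|\mathsf T(y\otimes1_{X^n})-E(y)\otimes1_{X^{1+n}}\|_2\le\varepsilon\|y\|_2.\]
\end{prop}
\begin{proof}
The map $\mathsf T$ is a contraction, and it is unchanged if its argument is first averaged over conjugations by elements of $K$. By (R2), $K$ contains all pure braids on the feet. We replace $y$ three times by an element of no larger norm. By Lemma \ref{lem:overunder}(2), each replacement changes $\mathsf T(y\otimes1)$ by at most $2^{-n/2}\|y\|_2$.

First apply the lemma to the right foot in each of the mutually orthogonal blocks $p_{a'}yp_a$. This replaces $y$ by $\bigoplus_a y_a\otimes1_{a^*}$ with $y_a\in\End(Y\otimes a)$.

Second, braid the left foot $a$ over $a^*$, apply the lemma to it, and braid it back. The result is $\sum_a e(y_a)\otimes p_a$. By (R3) it can be written as $\sum_c y^c\otimes W_c(\alpha)$. Neither step has changed the partial trace over $X$, so $y^{\one}=E(y)$.

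Third, conjugate by a mapping class of the handle that takes $\alpha$ to $\beta$, which gives $\sum_c y^c\otimes W_c(\beta)$. Apply the lemma to the right foot again. Closing the right foot of a rung colored by $c\ne\one$ gives zero, so we are left with $E(y)\otimes1_X$. This element is fixed by $\mathsf T$.
\end{proof}

\subsection{Erasing many handles}

After averaging, we can remove the handle by applying $\iota^*$. Doing this directly could multiply the earlier errors by $D^2$ at every step, so we first truncate.

\begin{prop}
\label{prop:erase}
For each $k\le m$ there is a positive linear map $\Phi_k:\End(X^{k+n})\to\End(X^n)$ with the following properties.
\begin{enumerate}
\item $\Phi_k$ is an average of maps $y\mapsto wyw^*$, where each $w$ is a linear combination of words $X^{k+n}\to X^n$ of width at most $k+n$.
\item $\tau(\Phi_k(y))\le\tau(y)$ for $y\ge0$.
\item $\tau(\Phi_k(z\otimes1_{X^n}))\ge\big(1-\frac1{2\Delta}\big)\tau(z)$ for every $z\ge0$ in $\End(X^k)$.
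\end{enumerate}
\end{prop}
\begin{proof}
Put $\eta=1/(6m\Delta)$. Equation \ref{eq:n} gives $\varepsilon^2\le\eta^3/\Delta^3$, and hence
\begin{align}
\label{eq:eta}
\Delta^2\varepsilon\le\eta,\qquad \Delta^2\varepsilon^2/\eta^2\le\eta.
\end{align}
Let $h=D^2\,\mathsf T(p\otimes1_{X^n})\in\QQ_{1+n}$, and let $q\in\QQ_{1+n}$ be its spectral projection for the interval $[0,1+\eta]$. Both commute with $K$. Since $\|p\|_2=1/D$, Proposition \ref{prop:twirl} gives $\|h-1\|_2\le D\varepsilon$, so $\tau(1-q)\le D^2\varepsilon^2/\eta^2$. Define
\[\Phi:\End(Y\otimes X\otimes X^n)\to\End(Y\otimes X^n),\qquad \Phi(y)=\frac1{1+\eta}\,\iota^*\,\mathsf T(qyq)\,\iota,\]
where $\iota$ acts on the middle factor. Compression by $\iota$ satisfies $\tau(\iota^*y\iota)=D^2\tau(py)$ and $\|\iota^*y\iota\|_1\le D^2\|y\|_1$. Thus for $y\ge0$ we have $\tau(\Phi(y))=(1+\eta)^{-1}\tau(qhq\,y)\le\tau(y)$. As $\Phi$ is positive, it is a contraction for $\|\cdot\|_1$ on self-adjoint elements.

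Now let $y\ge0$ lie in $\End(Y\otimes X)$ and put $f=E(y)^{1/2}$. By Equation \ref{eq:PP} we can write $y=fy'f$ with $0\le y'\le D^4$. Then $\|f\|_2^2=\tau(y)$ and $\|y'f\|_2^2\le D^4\tau(y)$. Both $\mathsf T$ and $E$ commute with multiplication by $f$. The Cauchy-Schwarz inequality and Proposition \ref{prop:twirl}, applied to $y'f$, give
\[\|\mathsf T(y\otimes1)-E(y)\otimes1\|_1\le\|f\|_2\cdot\varepsilon\|y'f\|_2\le D^2\varepsilon\,\tau(y).\]
Moreover,
\[(1+\eta)\Phi(y\otimes1)-E(y)\otimes1=\iota^*\Big(q\big(\mathsf T(y\otimes1)-E(y)\otimes1\big)q-E(y)\otimes(1-q)\Big)\iota.\]
Together with Equation \ref{eq:eta}, these give
\begin{align}
\label{eq:onestep}
\|\Phi(y\otimes1)-E(y)\otimes1\|_1\le\big(\eta+D^4\varepsilon+D^4\varepsilon^2/\eta^2\big)\tau(y)\le3\eta\,\tau(y).
\end{align}

Let $\Phi_k$ be the composite of the maps $\Phi$ for $Y=X^{k-1},X^{k-2},\dots,X^0$. Properties (1) and (2) hold by construction. Apply Equation \ref{eq:onestep} to the successive partial traces of $z$ and use that each $\Phi$ is a contraction. This yields $\|\Phi_k(z\otimes1)-\tau(z)1\|_1\le3k\eta\,\tau(z)\le\tau(z)/(2\Delta)$, which implies (3).
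\end{proof}

\section{Reshetikhin-Turaev invariants reduce to logarithmic width}
\label{sec:width}

The error in Proposition \ref{prop:erase}(3) is proportional to $\tau(z)$, however small that may be. This lets us turn the estimate into an exact skein relation, which then lowers the width of every closed word.

\subsection{Reducing the width}

\begin{prop}
\label{prop:compress}
In $\CC$ there is an identity
\begin{align}
\label{eq:compress}
1_{X^\ell}=\sum_i\lambda_i\,w_iv_i
\end{align}
with scalars $\lambda_i$ and words $v_i:X^\ell\to X^{2n}$ and $w_i:X^{2n}\to X^\ell$ of width at most $\ell+2n$.
\end{prop}
\begin{proof}
Let $z\in\End(X^\ell)$ be a nonzero projection. By Proposition \ref{prop:erase}, $\Phi_\ell(z\otimes1)\ne0$, so some word $w:X^{\ell+n}\to X^n$ of width at most $\ell+n$ has $w(z\otimes1)\ne0$. Bend the last $n$ handles around to form
\[v=(w\otimes1_{X^n})(1_{X^\ell}\otimes\cup_n):X^\ell\to X^{2n}.\]
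This is a multiple of a word of width at most $\ell+2n$, and $vz\ne0$ by rigidity.

Choose finitely many words $v_j$ spanning the same space as all words $X^\ell\to X^{2n}$ of width at most $\ell+2n$. We have just seen that $A=\sum_jv_j^*v_j$ annihilates no nonzero projection. So $A$ is invertible, and $A^{-1}$ is a polynomial in $A$. Expanding $1=\sum_j(A^{-1}v_j^*)v_j$ gives the identity.
\end{proof}

\begin{prop}
\label{prop:allgenus}
If $\CC\sim_m\DD$, then $\CC\sim_k\DD$ for every $k$.
\end{prop}
\begin{proof}
Since $m=2\ell+2n$, Lemma \ref{lem:transfer} shows that Equation \ref{eq:compress} holds in $\DD$ with the same words and scalars. We use induction on $k>m$.

Let $x=x_r\cdots x_1$ be a monomial of genus $k$, where each $x_j$ acts on one handle or on two adjacent handles. Before and after each $x_j$, insert Equation \ref{eq:compress} on the first $\ell$ handles and on the last $\ell$ handles. This expresses $\langle x\rangle$, with the same coefficients in $\CC$ and $\DD$, as a linear combination of composites of pieces
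\[(v\otimes1\otimes v')\,x_j\,(w\otimes1\otimes w'),\qquad(v\otimes1\otimes v')\,\iota^{\otimes k},\qquad(\iota^*)^{\otimes k}(w\otimes1\otimes w').\]
Here $v,v'$ are among the $v_i$, and $w,w'$ are among the $w_i$.

There are $k-2\ell\ge1$ handles in the middle, so no $x_j$ touches both outer blocks. Each piece is therefore a tensor product of two words, one containing each outer block. Carry out these two words one after the other. While one outer block occupies at most $\ell+2n$ handles, the other occupies at most $2n$. So the piece equals a word of width at most
\[(\ell+2n)+(k-2\ell)+2n=k-1.\]
By the induction hypothesis and Lemma \ref{lem:pad}, $\langle x\rangle_\CC=\langle x\rangle_\DD$.
\end{proof}

\subsection{Recovering the category}

It remains to pass from the invariants of all closed 3-manifolds to the category. This step is qualitative. It uses the uniqueness of fiber functors as McNamara and Wang do \cite{MW}, together with the idea of modularization due to Brugui\`eres and M\"uger \cite{Bru,Mug1}. We include the proof because we need an equivalence of ribbon categories. Write $L_{a_1,\dots,a_r}$ for the invariant of a framed oriented link $L$ colored by $a_1,\dots,a_r$.

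\begin{lem}
\label{lem:labels}
If $\CC\sim_k\DD$ for every $k$, then there is a bijection $\Irr(\CC)\to\Irr(\DD)$ preserving the invariants of all colored framed links.
\end{lem}
\begin{proof}
The two categories have the same $D$ and $\xi$, so $Z_\CC=Z_\DD$ by (R4). Let $L$ have $r$ components and let $f:\{1,\dots,r\}\to\{1,\dots,k\}$ be any map. For each $i$ in the image of $f$, take the product of $S^1$ with a sphere with $r_i=|f^{-1}(i)|$ holes. Glue it to the exterior of $L$ along the tori indexed by $f^{-1}(i)$, matching the circle factor with the meridians and the boundary circles with the longitudes. Call the resulting closed manifold $M$.

The $i$th piece has the TQFT vector $\sum_a(d_a/D)^{2-r_i}\,a^{\otimes r_i}$. By the gluing axiom,
\[D\,\xi^{e}Z_\CC(M)=\sum_{a\in\Irr(\CC)^k}\Big(\prod_{i=1}^k\frac{d_{a_i}^2}{D^2}\Big)\phi_{L,f}(a),\qquad\phi_{L,f}(a)=\frac{L_{a_{f(1)},\dots,a_{f(r)}}}{d_{a_{f(1)}}\cdots d_{a_{f(r)}}},\]
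where the integer $e$ does not depend on $\CC$. Regard the $\phi_{L,f}$ as functions on the finite set $\Irr(\CC)^k\sqcup\Irr(\DD)^k$. Split unions of links show that they span a unital algebra, and every function in this algebra has the same weighted sum over the two parts of the set.

Take $k=|\Irr(\CC)|$ and let $a^0$ list all simple objects of $\CC$. By interpolation, the algebra contains the indicator function of the set of points at which every $\phi_{L,f}$ has the same value as at $a^0$. Its weighted sum is positive on the first part, hence also on the second. We obtain a map $a\mapsto a'$ from $\Irr(\CC)$ to $\Irr(\DD)$ that preserves all link invariants divided by the dimensions of the colors.

The normalized Hopf link matrix $H$ is invertible, so this map is injective. By symmetry the two ranks are equal, and the map is bijective. The unit corresponds to the row of ones in $H$. The vector $(d_b^2/D^2)_b$ is the unique solution of $\sum_bH_{a,b}x_b=\delta_{a,\one}$. Hence $d_{a'}=d_a$, and the unnormalized invariants agree too.
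\end{proof}

\begin{thm}
\label{thm:width}
Let $\CC$ and $\DD$ be unitary modular categories of dimension at most $\Delta$. If $\CC\sim_m\DD$, then $\CC$ and $\DD$ are ribbon equivalent.
\end{thm}
\begin{proof}
By Proposition \ref{prop:allgenus} and Lemma \ref{lem:labels}, we may identify the simple objects so that all link invariants agree. Consider the category whose objects are sequences of colored oriented points and whose morphisms are linear combinations of the pairs $(t_\CC,t_\DD)$ of evaluations of colored framed tangles $t$. It is a ribbon $C^*$-category with finite dimensional morphism spaces. Its unit is simple because the link invariants agree. Let $\TT$ be its completion under direct sums and subobjects. The projections $F_1:\TT\to\CC$ and $F_2:\TT\to\DD$ are essentially surjective ribbon $*$-functors. They preserve traces, so they are faithful.

For $t\in\TT$, let $t_0\subset t$ be the image of the loop colored by $D^{-2}\sum_bd_b\,b$ around $t$. By the killing property, $F_i(t_0)$ is the $\one$-isotypic part of $F_i(t)$ for both $i$. The objects with $t=t_0$ therefore form a symmetric tensor $*$-category, on which $\Hom(\one,F_1(-))$ and $\Hom(\one,F_2(-))$ are symmetric fiber $*$-functors. Any two such functors are monoidally isomorphic \cite{DR,Mug2}. Using the inclusions $t_0\subset t$, we get isomorphisms
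\[\nu_t:\Hom(\one,F_1(t))\to\Hom(\one,F_2(t)),\qquad t\in\TT,\]
which are natural in $t$ and satisfy $\nu_{s\otimes t}(x\otimes y)=\nu_s(x)\otimes\nu_t(y)$.

By rigidity, $\nu$ gives bijections $\Hom(F_1(s),F_1(t))\to\Hom(F_2(s),F_2(t))$ that take $F_1(x)$ to $F_2(x)$ for every morphism $x$ of $\TT$. In terms of vectors in $\Hom(\one,-)$, both composition and tensor product consist of tensoring two vectors and applying a morphism of $\TT$. So the bijections respect both operations and define a monoidal equivalence $\CC\to\DD$. It preserves braidings and twists, since these come from $\TT$.
\end{proof}

\section{Logarithmic genus separates modular isotopes}
\label{sec:main}

Theorem \ref{thm:width} uses the vacuum projections, which are not part of a mapping class group representation. In Section \ref{sec:vacuum} we recover them at the cost of $2n$ more handles. Section \ref{sec:sharp} gives the lower bound, and Section \ref{sec:discussion} lists what remains open.

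\subsection{Finding the vacuum in the representation}
\label{sec:vacuum}

Let the braids $u_s$ act on $X\otimes X^n$ through the right foot of the first handle, and let $\pi\in\End(X^{1+n})$ be the projection onto the subobject that they all fix. A foot labeled by $\one$ braids trivially, so $\pi\ge p\otimes1$. The converse holds for most states of the last $n$ handles.

\begin{lem}
\label{lem:vacuum}
There is a projection $z\in\End(X^n)$ with $\tau(z)\le2^{-n}D^4$ and $\pi-p\otimes1\le1_X\otimes z$.
\end{lem}
\begin{proof}
The average $\bar u=2^{-n}\sum_su_s$ fixes the projection $\pi-p$, and $\pi-p\le1-p$. By Lemma \ref{lem:overunder}(1),
\[\tau(\pi-p)\le\|\bar u(1-p)\|_2^2=2^{-n}\tau(1-p)\le2^{-n}.\]
Let $B\subset X\otimes X^n$ be the image of $\pi-p$. By rigidity, this inclusion corresponds to a morphism $X^*\otimes B\to X^n$. Let $z$ be the projection onto its image $B'$. Then $B\subset X\otimes B'$, and $d_{B'}\le d_Xd_B\le2^{-n}D^{2n+4}$.
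\end{proof}

\begin{thm}
\label{thm:main}
Let $\CC$ and $\DD$ be unitary modular categories of dimension at most $\Delta$, and let $g\ge84\log_2\Delta+500$. The following are equivalent.
\begin{enumerate}
\item $\CC$ and $\DD$ are ribbon equivalent.
\item The projective representations $V_g(\CC)$ and $V_g(\DD)$ of $\Mod(\Sigma_g)$ are isomorphic.
\item $Z_\CC(M)=Z_\DD(M)$ for every closed oriented 3-manifold $M$ of Heegaard genus at most $2g+1$.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly (1) implies (3). Assume (3). The twists of both categories are roots of unity; let $r>0$ be a common multiple of their orders. Surgery on the $r$-framed unknot gives a lens space with invariant $\xi^{-1}$, so the two values of $\xi$ agree. A mapping torus of $\Sigma_g$ has Heegaard genus at most $2g+1$. By (R4), the two unitary representations of the free group on the Lickorish generators have the same character. They are therefore isomorphic, which gives (2).

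Assume (2), and let $U:V_g(\CC)\to V_g(\DD)$ be a projective isomorphism. Then $Ut_\delta U^{-1}=\lambda t_\delta$ for nonseparating curves $\delta$, and $\lambda$ does not depend on $\delta$ by (R1). Choose one foot from each of three handles. The lantern relation for these feet involves seven nonseparating curves, and by (R2) it holds exactly for the operators $t_\delta$. Thus $\lambda^4=\lambda^3$, so $\lambda=1$. By polar decomposition we may now take $U$ to be unitary.

Put $j=m+n$. The hypothesis on $g$ gives $g\ge12n+2=j+n$. In both categories, let $\pi$ act on handles $j,\dots,j+n$, and let the projection $z$ of Lemma \ref{lem:vacuum} act on handles $j+1,\dots,j+n$. Each $u_s$ is a product of inverse double braidings of feet of different handles. Such a double braiding equals $t_\delta t_{\alpha_j}^{-1}t_{\alpha_i}^{-1}$, where $\delta$ is a nonseparating curve enclosing the two feet. Hence $U$ intertwines the $u_s$, and $U\pi=\pi U$.

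Let $G_\CC\subset V_g(\CC)$ and $G_\DD\subset V_g(\DD)$ be the kernels of $z$. They are invariant under the algebra $\QQ_j$ of the first $j$ handles, and $\pi=p^{(j)}$ on each of them. Put
\[G=G_\CC\cap U^{-1}G_\DD.\]
By Equations \ref{eq:rank} and \ref{eq:n}, the codimension of $G$ is at most $2\cdot2^{-n}\Delta^3\dim V_g<\frac12\dim V_g$. The subspace $G$ is invariant under the Lickorish generators of the first $j$ handles. For $v\in G$ we have $p^{(j)}v\in G_\CC$ and
\[Up^{(j)}v=U\pi v=\pi Uv=p^{(j)}Uv\in G_\DD.\]
The projections $p^{(i)}$ with $i<j$ are conjugates of $p^{(j)}$ by products of those generators. So every monomial of genus $j$ preserves $G$ and commutes with $U$ on $G$.

We next find a vector in $G$ whose first $m$ handles are in the vacuum. Put $P=p^{(1)}\cdots p^{(m)}$, and let $N\in\End_\CC(X^j)$ be the projection onto the common kernel of the morphisms $Px$ with $x\in\QQ_j$. By Lemma \ref{lem:pad}, every word $X^j\to X^n$ of width at most $j$ annihilates $N$. Proposition \ref{prop:erase} then gives $\Phi_m(N)=0$ and
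\[1-\frac1{2\Delta}\le\tau(\Phi_m(1))=\tau(\Phi_m(1-N))\le1-\tau(N).\]
By Equation \ref{eq:rank}, $N$ has rank at most $\frac12\dim V_g$ on $V_g(\CC)$, so its image does not contain $G$. Hence there are $v'\in G$ and $x\in\QQ_j$ with $v=Pxv'\ne0$. This vector lies in $G$ and satisfies $Pv=v$.

Finally, let $y$ be a monomial of genus $m$. In either category $PyP=\langle y\rangle P$. Therefore
\[\langle y\rangle_\CC\,Uv=U\,PyP\,v=PyP\,Uv=\langle y\rangle_\DD\,Uv.\]
Thus $\CC\sim_m\DD$, and Theorem \ref{thm:width} gives (1).
\end{proof}

\subsection{Logarithmic genus is necessary}
\label{sec:sharp}

Our examples are untwisted Drinfeld doubles. For a finite group $G$, the unitary modular category $\ZZ(\Vect_G)$ has dimension $|G|^2$ and $\xi=1$. Its invariant of a closed connected 3-manifold $M$ is $|\Hom(\pi_1M,G)|/|G|$ \cite{FQ}.

Let $Q=(\mathbb Z/2)^2$ and $R=\FF_2Q=\FF_2[x,y]/(x^2,y^2)$. Let $J$ be the nilpotent Jordan block of size $r$, and make $A_r=\FF_2^r\oplus\FF_2^r$ an $R$-module by
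\[x(u,v)=(0,u),\qquad y(u,v)=(0,Ju).\]
This module is indecomposable and needs $r$ generators. There is an almost split sequence
\[0\to A_r\to A_{r-1}\oplus A_{r+1}\to A_r\to0,\]
see \cite[Chapter 4]{Ben}. This means that a homomorphism $B\to A_r$ from a finitely generated module lifts to the middle term if and only if it is not a split surjection \cite{ARS}. Applying $\Hom_R(B,-)$, we get
\begin{align}
\label{eq:AR}
|\Hom_R(B,A_{r-1}\oplus A_{r+1})|\le|\Hom_R(B,A_r\oplus A_r)|,
\end{align}
with equality if and only if $A_r$ is not a direct summand of $B$.

\begin{thm}
\label{thm:sharp}
Let $g\ge1$ and $r=2g+2$, and put
\[G=(A_{r-1}\oplus A_{r+1})\rtimes Q,\qquad G'=(A_r\oplus A_r)\rtimes Q.\]
Then $\ZZ(\Vect_G)$ and $\ZZ(\Vect_{G'})$ are inequivalent and have dimension $2^{16g+20}$. They have isomorphic mapping class group representations in every genus at most $g$, and equal invariants on all closed oriented 3-manifolds of Heegaard genus at most $2g+1$.
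\end{thm}
\begin{proof}
Both groups have order $2^{4r+2}=2^{8g+10}$. For a homomorphism $\psi:\pi_1M\to Q$, let $B_\psi(M)$ be the first homology over $\FF_2$ of the associated $Q$-cover, relative to the fiber over the base point. This $R$-module represents 1-cocycles, and it needs no more generators than $\pi_1M$. For every finite $R$-module $A$,
\begin{align}
\label{eq:count}
|\Hom(\pi_1M,A\rtimes Q)|=\sum_\psi|\Hom_R(B_\psi(M),A)|.
\end{align}
If $M$ has Heegaard genus less than $r$, then $A_r$ is not a summand of any $B_\psi(M)$, and the two invariants of $M$ agree. This applies to all mapping tori of surfaces of genus at most $g$. The corresponding unitary representations thus have equal characters and are isomorphic.

By Equations \ref{eq:AR} and \ref{eq:count}, the categories are inequivalent as soon as $A_r$ is a summand of $B_\psi(M)$ for one closed $M$ and one $\psi$. We construct such a pair by clasping, as in Levine's realization of Alexander polynomials \cite{Lev}. Present $A_r$ as the quotient of $R^r$ by the rows of a $k\times r$ matrix $(c_{ij})$. Start from $M_0=(S^1\times S^2)\#(S^1\times S^2)$ with a surjection $\psi:\pi_1M_0\to Q$, so that $B_\psi(M_0)=R^2$. In a ball, take an unlink $L_1,\dots,L_k,L'_1,\dots,L'_r$ with disjoint spanning disks. For each element of $Q$ occurring in $c_{ij}$, push a finger of $L_i$ and its disk along a path representing that element, and clasp it with $L'_j$. The disks of the $L_i$ stay disjoint from one another, and so do those of the $L'_j$. Let $M$ be the result of surgery with the framings given by the disks. Since $\psi$ kills all meridians and longitudes, it defines a homomorphism on $\pi_1M$.

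Every component of the lifted link bounds a disk, so the lifted meridians are linearly independent in the homology of the cover of the link exterior. The module of the exterior is therefore an extension of $R^2$ by the free module on the meridians, and it equals $R^2\oplus R^k\oplus R^r$. The punctured disks show that the longitude of $L_i$ is the row $(c_{ij})_j\in R^r$, and that the longitudes of the $L'_j$ lie in $R^k$. Dividing by the longitudes, we find that $B_\psi(M)$ is the direct sum of $R^2$, a quotient of $R^k$, and $A_r$.
\end{proof}

\subsection{Discussion}
\label{sec:discussion}

Let $g(\Delta)$ be the least positive genus whose representations separate all unitary modular categories of dimension at most $\Delta$. Theorems \ref{thm:main} and \ref{thm:sharp} give
\[\frac{\log_2\Delta-20}{16}\le g(\Delta)\le\lceil84\log_2\Delta\rceil+500.\]
In particular, any two unitary modular isotopes are separated in logarithmic genus, whether or not they are related by zesting.

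We have used unitarity both for the estimates in Section \ref{sec:erase} and to carry relations from one category to the other. Our results do not cover general modular categories.

\begin{quest}
If two modular categories, not assumed unitary, have different mapping class group representations, do they differ in a genus that is logarithmic in their Frobenius-Perron dimensions?
\end{quest}

The categories of Theorem \ref{thm:sharp} have simultaneously conjugate $S$- and $T$-matrices, but we have not shown that the conjugating matrix can be chosen to be a permutation.

\begin{quest}
Is logarithmic genus still necessary for pairs of modular isotopes?
\end{quest}

Those examples are also gauge theories, and the lower bound comes from subgroups that need many generators.

\begin{quest}
Is there one genus that separates all unitary modular categories with no nontrivial Tannakian subcategory?
\end{quest}

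\end{document}
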